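\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hub}{\mathrm{Hub}}
\newcommand{\diam}{\mathrm{diam}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\title{A PTAS for Edge Connectivity of Every Fixed Order\\ in Planar and Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of buying a minimum-weight multiset of edges that contains a prescribed number of edge-disjoint paths between prescribed pairs of vertices. A polynomial-time approximation scheme (PTAS) was known for planar graphs when each vertex has a requirement in $\{0,1,2,3\}$ and each pair asks for the smaller of its two requirements. We give an efficient PTAS for every fixed bound on the requirements, for arbitrary pairs, and for every class of graphs that excludes a fixed minor. For vertex requirements in planar graphs it runs in $O(n\log n)$ time. With no bound on the requirements we give a quasi-polynomial-time scheme. The main step is the construction, in any minor-free graph, of a light subgraph that nearly preserves the minimum Steiner tree of every set of terminals.
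\end{abstract}

\section{Introduction}

A communication network should keep its sites connected when some of its links fail. In the \emph{survivable network design problem} (SNDP) we are given an $n$-vertex graph $G$ with nonnegative edge weights $w$, and a set of \emph{demands} $(u,v,\rho)$ whose \emph{requirements} $\rho$ are positive integers. A solution is a multi-subgraph of $G$ that contains $\rho$ edge-disjoint $u$-to-$v$ paths for every demand. It may use several copies of an edge and pays for each of them. This is the \emph{relaxed} version of the problem; the \emph{strict} version allows one copy only. We call the ends of the demands \emph{terminals}, and we write $Q$ for the set of terminals and $\OPT$ for the least weight of a solution. In the special case of \emph{vertex requirements}, each vertex has a number $r(v)$ and each pair $u,v$ requires $\min\{r(u),r(v)\}$ paths. When $r$ takes values in $\{0,\dots,k\}$ we call this case $k$-ECP. Thus $1$-ECP is the Steiner tree problem, and SNDP with unit requirements is the Steiner forest problem.

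In general graphs SNDP is APX-hard, and Jain~\cite{Jain} gave a $2$-approximation. In planar graphs there are approximation schemes for Steiner tree~\cite{BKM} and Steiner forest~\cite{BHM,EKM}. Borradaile and Klein~\cite{BK} gave an efficient\footnote{A PTAS is \emph{efficient} if the degree of the polynomial bounding its running time does not depend on $\epsilon$.} PTAS for $2$-ECP, which extends to graphs of bounded genus~\cite{BDT}. Borradaile and Zheng~\cite{BZ} gave one for $3$-ECP. They point out that their proof does not extend to the torus, and that an extension to all $k$ announced earlier was never carried out. For $k\ge4$, the schemes we know of are for spanning problems, in which all vertices have the same requirement~\cite{DHM,NTZ}.

Less is known for graphs that exclude a fixed minor. Subset TSP has an efficient PTAS~\cite{CFKL}, and Steiner tree and Steiner forest have quasi-polynomial-time schemes~\cite{CA}. Recently Le~\cite{Le26} obtained a randomized PTAS for Steiner tree from an embedding into graphs of treewidth $O(\log n/\epsilon)$.

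We remove three restrictions from the theorem of Borradaile and Zheng: the bound of three, the form of the demands, and planarity.

\begin{theorem}\label{thm:main}
Fix integers $h,k$ and $\epsilon>0$. There is a deterministic polynomial-time algorithm that, given an instance of SNDP on a $K_h$-minor-free graph with all requirements at most $k$, finds a solution of weight at most $(1+\epsilon)\OPT$. The degree of the polynomial depends on neither $k$ nor $\epsilon$. For planar instances of $k$-ECP the running time is $O(n\log n)$.
\end{theorem}

To our knowledge this is new already for $k=1$, where it gives a PTAS for Steiner forest and an efficient PTAS for Steiner tree in minor-free graphs. We also treat requirements that are not bounded.

\begin{theorem}\label{thm:unbounded}
Fix $h$ and $\epsilon>0$, and consider $K_h$-minor-free graphs with requirements written in binary.
\begin{itemize}
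\item[(a)] For SNDP, a randomized algorithm finds a solution of expected weight at most $(1+\epsilon)\OPT$ in time $2^{(\log n)^{O(1)}}$ times a polynomial in the input length.
\item[(b)] For vertex requirements whose positive values are within a fixed factor of each other, there is an efficient PTAS. This includes requirements in $\{0,k\}$ with $k$ part of the input.
\end{itemize}
\end{theorem}

We do not know how to make the time in (a) polynomial, even for planar graphs. We claim nothing about the strict version.

Theorem~\ref{thm:main} rests on a statement about Steiner trees alone, which may have other uses. Let $\St_G(X)$, or $\St(X)$, be the least weight of a connected subgraph of $G$ that contains $X$.

\begin{theorem}[Steiner Spanner Theorem]\label{thm:spanner}
Fix $h$ and $\epsilon>0$. Given a connected $K_h$-minor-free graph $G$ and a vertex set $Q$, one can find a subgraph $G^*$ such that $w(G^*)\le f(h,\epsilon)\,\St_G(Q)$ and
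\[
\St_{G^*}(X)\le(1+\epsilon)\,\St_G(X)\qquad\text{for every }X\subseteq Q .
\]
The running time is polynomial, of degree independent of $\epsilon$.
\end{theorem}

For $|X|=2$ this is the subset spanner of Cohen-Addad, Filtser, Klein and Le~\cite{CFKL}, which our proof uses. For larger sets, the planar spanner of~\cite{BKM} has an additive error of $\epsilon\,\St(Q)$, and we know of no light Steiner tree spanner for minor-free graphs (see the discussion in~\cite{Le26}).

The rest of this introduction outlines the algorithm and explains why Steiner trees suffice for higher connectivity.

\subsection{Overview of the PTAS}

We follow Klein's framework~\cite{Klein}, preceded by the clustering of Bateni, Hajiaghayi and Marx~\cite{BHM}. Here $O$-notation hides factors that depend on $h$, $k$ and $\epsilon$.
\begin{description}
\item[Step 1:] Split the demands into subinstances whose Steiner trees have total weight $O(\OPT)$. The remaining steps treat each subinstance separately.
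\item[Step 2:] Find a \emph{spanner}: a subgraph of weight $O(\St(Q))$ that contains a nearly optimal solution.
\item[Step 3:] Contract a light set of edges of the spanner, leaving a graph of bounded branchwidth.
\item[Step 4:] Solve the problem in this graph, nearly optimally, by dynamic programming.
\item[Step 5:] Add $k$ copies of each contracted edge.
\end{description}
The new work is in Steps 2 and 4. Let $\lambda_H(u,v)$ be the greatest number of edge-disjoint $u$-to-$v$ paths in $H$. Step 2 is justified by the following theorem, in which the requirements play no part.

\begin{theorem}[Structure Theorem]\label{thm:structure}
Let $G^*$ be as in Theorem~\ref{thm:spanner}. For every multi-subgraph $H$ of $G$ there is a multi-subgraph $H'$ of $G^*$ with $w(H')\le(1+\epsilon)w(H)$ and $\lambda_{H'}(u,v)\ge\lambda_H(u,v)$ for all $u,v\in Q$.
\end{theorem}

Step 4 cannot be exact, because Steiner forest is NP-hard on graphs of bounded treewidth (see~\cite{BHM}). In Section~\ref{sec:dp} we strengthen the demands, at small cost, until only $O(\log\log n)$ of them cross any separator of the decomposition. The strengthened instance can then be solved exactly. Section~\ref{sec:proofs} puts the steps together.

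\subsection{Reduction to Steiner trees}

To move a solution into the spanner, we want to cut it into trees and replace each tree by another one on the same terminals. The danger is that one tree may carry several disjoint paths which its replacement cannot carry. Borradaile and Zheng avoid this for $k=3$ by a study of minimally triconnected planar graphs. In fact a safe way of cutting exists in every graph. Say that a vertex set $U$ \emph{splits} a set $X$ if both $X\cap U$ and $X\setminus U$ are nonempty.

\begin{theorem}[Connectivity Separation Theorem]\label{thm:separation}
Let $H$ be a multigraph and $Q\subseteq V(H)$. There are edge-disjoint trees $T_1,\dots,T_q$ in $H$ such that, for all $u,v\in Q$, every vertex set that splits $\{u,v\}$ splits at least $\lambda_H(u,v)$ of the sets $V(T_i)\cap Q$.
\end{theorem}

This is a short consequence of the reduction lemma of Chekuri and Korula~\cite{CK}. It is essentially the hypergraph splitting-off theorem of B\'erczi et al.~\cite{BCKK}; the link between the two is explained in~\cite{CCK}. What we add is its use for spanners. Since there may be many trees, an additive error for each tree would be too costly. This is why Theorem~\ref{thm:spanner} must be multiplicative.

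The proof of Theorem~\ref{thm:spanner} works one distance scale at a time. Where the terminals look like points on a line, shortest paths are nearly optimal Steiner trees and the subset spanner is enough. Everywhere else we add a constant number of trees for each point of a net. A potential argument shows that these additions are light when summed over all scales.

\section{Edge-connectivity basics}\label{sec:basics}

We assume that $G$ is connected and simple and has positive weights, since we may contract edges of weight zero and keep only the lightest of any parallel edges. Distances in $G$ are denoted by $d$. A multi-subgraph is also written as its vector $x$ of edge multiplicities. Multiplicities above the largest requirement are never needed.

The \emph{cut LP} minimizes $w\cdot x$ over real $x\ge0$, subject to $x(\delta(U))\ge\rho$ for every demand $(u,v,\rho)$ and every $U$ that splits $\{u,v\}$. Here $\delta(U)$ is the set of edges leaving $U$. By Menger's theorem its integral solutions are the solutions of SNDP. In polynomial time one can solve the LP and find an integral solution of at most twice its value~\cite{Jain}.

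The relation $\lambda_H(u,v)\ge\rho$ is an equivalence relation, whose classes we call the \emph{$\rho$-classes} of $H$. Contract the edges of value at least $\rho$ in a Gomory--Hu tree~\cite{GH} of $H$. The result is the \emph{class tree}: its nodes are the $\rho$-classes, and each of its edges defines a cut that contains fewer than $\rho$ edges of $H$.

\begin{theorem}[Mader~\cite{Mader}]\label{thm:mader}
Let $s$ be a vertex of a multigraph with even degrees. The edges at $s$ can be paired so that replacing each pair $sp,sq$ by an edge $pq$, and discarding loops and $s$, preserves $\lambda(u,v)$ for all $u,v\ne s$.
\end{theorem}

This operation is called \emph{splitting off} $s$. It keeps all degrees even.

\begin{lemma}\label{lem:diam}
For every multi-subgraph $H$ of $G$ and every $\rho\ge1$, the sum of $\diam_G(K)$ over the $\rho$-classes $K$ of $H$ is at most $w(H)$.
\end{lemma}

\begin{proof}
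From each class with at least two vertices choose a pair that attains the diameter. Double every edge of $H$ and split off all vertices that were not chosen. Weigh each edge by the distance in $G$ between its ends, so that splitting off does not increase the weight. We obtain a multigraph of weight at most $2w(H)$ whose $2\rho$-classes are the chosen pairs.

Let $\{u,v\}$ be a leaf of its class tree, or the only node. Cuts have even size, so at most $2\rho-2$ edges leave $\{u,v\}$. Both vertices have degree at least $2\rho$, so at least $\rho+1$ edges join them. A family of edge-disjoint paths between other vertices uses at most $\rho-1$ of these edges, because a path that uses one must enter and leave $\{u,v\}$. Hence we can delete two $uv$ edges without changing the connectivity between other vertices. This removes weight $2d(u,v)$. Now split off $u$ and $v$ and repeat.
\end{proof}

\section{Connectivity Separation}\label{sec:separation}

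The \emph{element connectivity} of two terminals is the greatest number of paths between them that share no edge and no non-terminal vertex.

\begin{lemma}[Reduction Lemma, Chekuri and Korula~\cite{CK}]\label{lem:reduction}
Let $e$ be an edge between two non-terminals of a graph. Then deleting $e$ preserves the element connectivity of every pair of terminals, or contracting $e$ does.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Form a graph with terminal set $Q$ and one non-terminal for each edge of $H$, parallel copies being distinct. Join each terminal to the edges incident to it, and join two edges if they have a common end outside $Q$. Edge-disjoint paths of $H$ give paths of the new graph that share no edge and no non-terminal. So terminals $u,v$ have element connectivity at least $\lambda_H(u,v)$.

Apply Lemma~\ref{lem:reduction} until no two non-terminals are adjacent. The non-terminals now stand for disjoint sets of edges of $H$. Each set forms a connected subgraph that contains the terminals adjacent to it. Let $T_1,\dots,T_q$ be spanning trees of these subgraphs.

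Suppose $U$ splits $\{u,v\}$. The reduced graph has $\lambda_H(u,v)$ paths from $u$ to $v$ with no common non-terminal, and each alternates between terminals and non-terminals. So each path has a non-terminal that is adjacent to a terminal in $U$ and to a terminal outside $U$. These non-terminals give the required trees.
\end{proof}

\subsection{The Steiner Spanner Theorem implies the Structure Theorem}

Let $T_1,\dots,T_q$ be the trees that Theorem~\ref{thm:separation} gives for $H$. Choose a connected subgraph $Y_i$ of $G^*$ that contains $V(T_i)\cap Q$ and has weight at most $(1+\epsilon)w(T_i)$. Let $H'$ be the sum of the $Y_i$, with multiplicities. Then $w(H')\le(1+\epsilon)w(H)$. A cut that separates terminals $u$ and $v$ is crossed by at least $\lambda_H(u,v)$ of the $Y_i$. Theorem~\ref{thm:structure} follows by Menger's theorem. \qed

\section{Correctness of the spanner}\label{sec:spanner}

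We prove Theorem~\ref{thm:spanner} in Sections~\ref{sec:flat}--\ref{sec:construction}, and give a faster construction for planar graphs in Section~\ref{sec:bricks}. In both we may take $\epsilon\le1/2$ and prove the factor $1+O(\epsilon)$, where the hidden constant is absolute. The next theorem lets us consider small sets only.

\begin{theorem}[Borchers and Du~\cite{BD}]\label{thm:bd}
Let $t=2^{\lceil1/\epsilon\rceil}$. In any connected graph, every vertex set $X$ is the union of sets $X_1,\dots,X_q$ of size at most $t$ that form a connected hypergraph and satisfy $\sum_i\St(X_i)\le(1+\epsilon)\St(X)$.
\end{theorem}

For a constant number of vertices, a minimum Steiner tree of a minor-free graph can be found in $O(n\log n)$ time~\cite{EMV}.

\subsection{Flat terminals}\label{sec:flat}

\begin{definition}
Let $L>0$ and $0<\eta<1$. A terminal $a$ is \emph{$(L,\eta)$-flat} if, among the terminals within distance $L$ of $a$, there is one, $u$, such that all $x,y$ among them satisfy
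\[
d(x,y)\le|d(u,x)-d(u,y)|+\eta L .
\]
\end{definition}

Flatness can be tested in polynomial time. The following lemma holds in every graph. It is in the spirit of Jones's traveling salesman theorem~\cite{Jones} and of the potential arguments for light spanners in~\cite{BLW,Le20}.

\begin{lemma}\label{lem:flat}
For each $L=2^i$, $i\in\mathbb Z$, let $A_L$ be a set of terminals that are not $(L,\eta)$-flat and are at pairwise distance more than $\eta L$. Then $\sum_L L|A_L|\le c(\eta)\St(Q)$, where $c(\eta)=O(\eta^{-2}\log(2/\eta))$.
\end{lemma}

\begin{proof}
View edges as continuous segments. A \emph{network} is a finite connected graph with edge lengths, together with a map into $G$ that does not increase distances. For points of a network, $d$ denotes the distance between their images. Let $\Phi(\sigma)$ be the infimum of the lengths of the networks that come within distance $\sigma$ of every terminal. Then $\Phi$ is nonincreasing and $0\le\Phi\le\St(Q)$. The infimum is unchanged if we allow trees only, since a cycle can be opened at a point.

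Fix $L$ and put $\sigma=\eta L/15$. We will show that
\begin{equation}\label{eq:drop}
L|A_L|=O(\eta^{-2})\,\bigl(\Phi(\sigma)-\Phi(11L)\bigr).
\end{equation}
Summing~\eqref{eq:drop} over $L$ proves the lemma, because the differences form $\lceil\log_2(165/\eta)\rceil$ series, each bounded by a telescoping one.

Let $T_0$ be a tree network within $\sigma$ of every terminal, and put $\Delta=w(T_0)-\Phi(11L)$. It is enough to show $L|A_L|=O(\eta^{-2})\Delta$. We shorten $T_0$ in three ways. Each keeps the network within $11L$ of every terminal, and so saves at most $\Delta$.

\medskip\noindent\textbf{Leaves.}
Let $T$ be a shortest closed subtree of $T_0$ such that every point of $T_0$ is within $\sigma$ of $T$ along $T_0$. For each terminal $x$ fix a point $p(x)\in T$ with $d(x,p(x))\le2\sigma$. If $T$ is a single point, then every terminal is flat and $A_L$ is empty. Otherwise a path of length $\sigma$ in $T_0\setminus T$ hangs from each leaf of $T$, or that leaf could be retracted. So $T$ has at most $\Delta/\sigma$ leaves. It is therefore a union of at most $2\Delta/\sigma$ \emph{chains}, the maximal paths with no branch point in their interior.

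The points $p(a)$, $a\in A_L$, are more than $\eta L-4\sigma\ge\eta L/2$ apart. Discard every $a$ for which $p(a)$ is within $10L$, along its chain, of an end of the chain. This discards $O(\Delta/(\eta\sigma))$ terminals. For each remaining $a$, let $I(a)$ be the subpath of its chain of length $20L$ centered at $p(a)$. Each of these intervals meets $O(1/\eta)$ others. So we can keep an $\Omega(\eta)$ fraction of them that are pairwise disjoint. It remains to show that $O(\Delta/\sigma)$ intervals are kept.

\medskip\noindent\textbf{Crooked intervals.}
Call a kept interval \emph{crooked} if its ends are at distance less than $20L-\sigma$, and \emph{straight} otherwise. Replacing every crooked interval by a shortest path saves at least $\sigma$ for each. So at most $\Delta/\sigma$ intervals are crooked.

\medskip\noindent\textbf{Straight intervals.}
Let $I(a)$ be straight. The distance between two of its points is then at least their distance along $I(a)$ minus $\sigma$. Suppose that $p(x)\in I(a)$ for every terminal $x$ within $L$ of $a$, and let $\tau(x)$ be the position of $p(x)$ along $I(a)$. Then
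\[
|\tau(x)-\tau(y)|-5\sigma\le d(x,y)\le|\tau(x)-\tau(y)|+4\sigma
\]
for all such $x,y$. If $u$ minimizes $\tau$, it follows that $d(x,y)\le|d(u,x)-d(u,y)|+13\sigma$. So $a$ is flat, a contradiction. Hence there is a point $q(a)\in T\setminus I(a)$ with $d(p(a),q(a))\le L+4\sigma\le2L$.

Suppose there are $M$ straight intervals. Delete from $T$ the two open halves of each, which have length $10L$ apiece. This leaves $2M+1$ components, and each center $p(a)$ is a component by itself. If $q(a)$ was deleted, move it to the nearer end of the half that contained it; that half belongs to another interval. Thus each center has a \emph{link}, a path of length at most $7L$ to a different component.

The links form a loopless graph on the components in which $M$ nodes have positive degree. It contains a forest with $M'\ge M/2$ links. Add these links, and then restore $2M-M'$ of the halves to make the network connected. Every point of $T$ is within $5L$ of the result, and we have saved at least $3LM'$. So $M\le2\Delta/(3L)$, which completes the proof of~\eqref{eq:drop}.
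\end{proof}

\subsection{Hubs}\label{sec:hubs}

We use two known properties of $K_h$-minor-free graphs. The first is a case of the shortcut partition theorem. The second is the boundedness of the weak coloring numbers.

\begin{theorem}[Chang et al.~\cite{CCLMST}]\label{thm:shortcut}
There is an integer $c\ge1$, depending only on $h$, with the following property. For any $\Delta>0$, a $K_h$-minor-free graph can be partitioned in polynomial time into connected \emph{cells} of diameter at most $\Delta$, such that vertices at distance at most $\Delta$ are at most $c$ edges apart once the cells are contracted.
\end{theorem}

\begin{theorem}[\cite{HOQRS,Dvorak}]\label{thm:wcol}
For all $h,r$ there is an $\omega$ such that the vertices of a $K_h$-minor-free graph can be ordered, in polynomial time of degree independent of $r$, as follows. For each vertex $x$, at most $\omega$ vertices $y$ are the least vertex of some $x$-to-$y$ path with at most $r$ edges.
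\end{theorem}

Together they give a metric form of weak coloring, of the kind studied by Bourneuf and Pilipczuk~\cite{BP}.

\begin{lemma}\label{lem:hubs}
Let $G$ be $K_h$-minor-free, $L>0$ and $0<\eta<1$. We can compute for each vertex $a$ a set $\Hub(a)$ of at most $\omega=\omega(h,\eta)$ vertices with the following property. For every tree $T$ in $G$ of weight at most $L$, some vertex $z$ is within $\eta L$ of a vertex of $T$ and lies in $\Hub(a)$ for all $a\in V(T)$.
\end{lemma}

\begin{proof}
Put $\Delta=\eta L/(2c+1)$. Apply Theorem~\ref{thm:shortcut} to each component of the subgraph formed by all vertices and the edges of weight at most $\Delta$. Contract the cells in $G$, and order them by Theorem~\ref{thm:wcol} with $r=\lceil c(2L/\Delta+2)\rceil$. Fix one vertex in each cell as its center. Let $\Hub(a)$ consist of the centers of the cells $y$ that are least on some path with at most $r$ edges from the cell of $a$ to $y$.

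Consider $T$. For each pair $u,v\in V(T)$ at distance at most $\Delta$ along $T$, including $u=v$, fix a route of at most $c$ steps from the cell of $u$ to the cell of $v$ that uses edges of weight at most $\Delta$. Let $\mathcal C$ be the set of cells on these routes. Every vertex of such a cell is within $(2c+1)\Delta=\eta L$ of a vertex of $T$.

A path of $T$ can be cut greedily into at most $2L/\Delta+1$ parts, each being a single edge or having weight at most $\Delta$. Hence the cell of any $a\in V(T)$ is joined to every cell of $\mathcal C$ by a path of at most $r$ edges inside $\mathcal C$. Take $z$ to be the center of the least cell of $\mathcal C$.
\end{proof}

The next lemma assembles a Steiner tree from pieces that each contain one terminal. It plays the role that the tree closure lemma of~\cite{EKMPS} plays in unweighted graphs.

\begin{lemma}\label{lem:split}
Let $X$ be a set of at most $t$ vertices with $\St(X)\le L$. There are sets $Y_a\subseteq\Hub(a)$, $a\in X$, such that the sets $\{a\}\cup Y_a$ form a connected hypergraph and
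\[
\sum_{a\in X}\St(\{a\}\cup Y_a)\le\St(X)+2t\eta L .
\]
\end{lemma}

\begin{proof}
We divide a minimum Steiner tree for $X$ recursively. A \emph{piece} consists of a subtree $T$, a nonempty set $X'\subseteq X\cap V(T)$, and a list of \emph{attachments} $(p,z)$. Each attachment satisfies $p\in V(T)$, $d(p,z)\le\eta L$, and $z\in\Hub(a)$ for all $a\in X'$. The first piece is the whole tree with the set $X$ and no attachment.

Suppose a piece has $|X'|\ge2$. Apply Lemma~\ref{lem:hubs} to the minimal subtree of $T$ that spans $X'$. This gives a vertex $p$ of that subtree and a common hub $z$ of $X'$ with $d(p,z)\le\eta L$. We can write $T$ as a union of edge-disjoint subtrees $T_1,T_2$ that meet at $p$, and partition $X'$ into nonempty sets $X_1\subseteq V(T_1)$ and $X_2\subseteq V(T_2)$. Indeed, if $p\in X'$ we take $T_1=X_1=\{p\}$, and otherwise two components of $T-p$ meet $X'$. Give $(p,z)$ to both new pieces. Give each old attachment to one new piece that contains its first vertex.

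At the end there is one piece for each $a\in X$. Let $Y_a$ be the set of hubs in its attachments. The trees are edge-disjoint and there are $2(|X|-1)$ attachments, which gives the bound. By induction from the last division to the first, the final pieces that descend from any piece form a connected hypergraph, since its two halves share the hub $z$.
\end{proof}

\subsection{Proof of the Steiner Spanner Theorem}\label{sec:construction}

\begin{theorem}[Cohen-Addad, Filtser, Klein and Le~\cite{CFKL}]\label{thm:subset}
Given a $K_h$-minor-free graph and terminals $Q$, one can find, in time polynomial in the input size and $1/\epsilon$, a subgraph $G_0$ of weight $O_{h,\epsilon}(\St(Q))$ that preserves all distances between terminals up to a factor $1+\epsilon$.
\end{theorem}

Let $t$ be as in Theorem~\ref{thm:bd} and put $\eta=\epsilon/t$. For each power of two $L$, choose a maximal set $N_L\subseteq Q$ with pairwise distances more than $\eta L$. Let $A_L$ be the set of its members that are not $(L,\eta)$-flat. This set is empty if $L$ is less than the least edge weight or if $\eta L\ge w(G)$, so only polynomially many scales matter.

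Start with $G_0$. For every $L$, every $a\in A_L$, and every subset $Y$ of the set $\Hub(a)$ at scale $L$ with $\St(\{a\}\cup Y)\le2L$, add a minimum Steiner tree for $\{a\}\cup Y$. Call the result $G^*$. By Lemma~\ref{lem:flat},
\[
w(G^*)\le w(G_0)+2^{\omega+1}\sum_LL|A_L|=O_{h,\epsilon}(\St(Q)).
\]

By Theorem~\ref{thm:bd} it suffices to consider $X\subseteq Q$ with $2\le|X|\le t$. Put $\ell=\St(X)$ and choose $L$ with $2\ell\le L<4\ell$. Move each vertex of $X$ to a nearest member of $N_L$, obtaining a set $X'$. Then $\St(X')\le\ell+\epsilon L\le L$, and $G_0$ joins $X$ to $X'$ at cost at most $(1+\epsilon)\epsilon L$. There are two cases.

\medskip\noindent\textbf{Case 1: some $a\in X'$ is flat.}
All of $X'$ is within $L$ of $a$. Sort $X'$ by distance from the terminal $u$ that witnesses flatness. The distances between consecutive vertices sum to at most $\diam(X')+t\eta L\le\St(X')+\epsilon L$. So $G_0$ connects $X'$ at $1+\epsilon$ times this cost.

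\medskip\noindent\textbf{Case 2: $X'\subseteq A_L$.}
Each set $\{a\}\cup Y_a$ given by Lemma~\ref{lem:split} has a Steiner tree of weight at most $L+2\epsilon L\le2L$. So $G^*$ contains a minimum Steiner tree for each of them, and it connects $X'$ at cost at most $\St(X')+2\epsilon L$.

\medskip
In both cases $\St_{G^*}(X)\le(1+\epsilon)(\ell+4\epsilon L)=(1+O(\epsilon))\ell$. This proves Theorem~\ref{thm:spanner}. \qed

\subsection{Mortar graph, bricks and portals}\label{sec:bricks}

This subsection is needed only for the $O(n\log n)$ bound in Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:planar}
Fix $\epsilon,\gamma\in(0,1)$. Given a planar graph $G$ and terminals $Q$, we can find in $O(n\log n)$ time a subgraph $G^*$ of weight $O_{\epsilon,\gamma}(\St(Q))$ and a set $Z\subseteq E(G^*)$ of weight at most $\gamma\,\St(Q)$ with the following property. Every $X\subseteq Q$ lies in a connected subgraph $Y$ of $G^*$ with $w(Y\setminus Z)\le(1+\epsilon)\St(X)$.
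\end{lemma}

We use the construction of Borradaile, Klein and Mathieu with a different choice of portals.

\begin{lemma}[\cite{BKM}, Lemmas 6.6 and 6.10]\label{lem:mortar}
For fixed $\delta>0$, one can compute in $O(n\log n)$ time a \emph{mortar graph}: a subgraph of $G$ that spans $Q$ and has weight $O(\St(Q)/\delta)$. Every other edge lies in one \emph{brick}, the part of $G$ enclosed by a face of the mortar graph, boundary included. The boundary $\partial B$ of a brick $B$ consists of four consecutive paths $W_B,S_B,E_B,N_B$. With distances $d_B$ measured in $B$:
\begin{enumerate}
\item $N_B$ is a shortest path, and every proper subpath of $S_B$ weighs at most $1+\delta$ times the distance between its ends.
\item The construction provides $O(\delta^{-3})$ \emph{anchors} on $S_B$. Every inner vertex $x$ of $S_B$ is within $\delta\,d_B(x,N_B)$ of an anchor, along $S_B$.
\item $\sum_B\bigl(w(W_B)+w(E_B)\bigr)\le2\delta\,\St(Q)$.
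\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:planar}]
Let $t$ be as in Theorem~\ref{thm:bd}, $\eta=\epsilon/t$ and $\delta=\gamma\eta/34$. For a brick $B$ put $\mu=w(W_B)+w(E_B)$. Let $Z_B$ consist of $W_B$, $E_B$, and the longest prefix and longest suffix of weight at most $4\mu/\eta$ of each of $N_B$ and $S_B$. Then $w(Z_B)\le17\mu/\eta$, so $Z=\bigcup_BZ_B$ has the required weight.

For each anchor $s$ put $g(s)=d_B(s,N_B)$. Make $s$ and a nearest vertex of $N_B$ \emph{portals}. The vertices of $N_B$ within $2g(s)/\eta$ of $s$ span a subpath of weight at most $4g(s)/\eta$. Choose $O(\eta^{-2})$ further portals so that every vertex of this subpath is within $\eta g(s)$ of one, along $N_B$. Let $G^*$ consist of the mortar graph and, in each brick, a minimum Steiner tree for each set of portals. A brick has a constant number of portals and each tree weighs at most $w(\partial B)$. This gives the weight and time bounds.

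Cut a minimum Steiner tree at the vertices of the mortar graph. Each part is an edge of the mortar graph, or a tree in one brick with its leaves on the boundary. By Theorem~\ref{thm:bd}, applied in the brick, it suffices to connect a set $X$ of at most $t$ vertices of $\partial B$ at cost $(1+O(\epsilon))\ell$ outside $Z$, where $\ell=\St_B(X)$.

Suppose first that $X$ meets $W_B\cup E_B$, say $W_B$. If $\ell\le\mu/\eta$, then all of $X$ is within $2\mu/\eta$ of both ends of $W_B$. If $X$ also meets $E_B$, then $w(N_B)\le2\mu/\eta$. By property~1, $X$ lies in one component of $Z_B$, and we are done. If $\ell>\mu/\eta$, slide the vertices of $X$ on $W_B$ and $E_B$ along $Z_B$ to the ends of $N_B$. This increases $\St_B(X)$ by at most $\mu<\eta\ell$.

So we may assume that $X$ consists of vertices of $N_B$ and inner vertices of $S_B$. If it avoids $N_B$, the subpath of $S_B$ that it spans weighs at most $(1+\delta)\ell$. Otherwise each $x\in X\setminus N_B$ has $d_B(x,N_B)\le\ell$, and so is within $\delta\ell$ of its anchor.

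If all these anchors $s$ have $g(s)\le\eta\ell$, move each such $x$ through its anchor to $N_B$. If one of them has $g(s)>\eta\ell$, then $g(s)\le2\ell$ and all of $X$ is within $2\ell<2g(s)/\eta$ of $s$. In that case move each vertex of $X\cap N_B$ to a portal chosen for $s$, and each other vertex of $X$ to its anchor.

In both cases each vertex moves at most $2\eta\ell$ along $G^*$, so the new set $X'$ has $\St_B(X')\le(1+2\epsilon)\ell$. It lies on the shortest path $N_B$ or consists of portals, so $G^*$ connects it at cost $\St_B(X')$. The total cost is at most $(1+4\epsilon)\ell$.
\end{proof}

\section{Dynamic programming on graphs with small branchwidth}\label{sec:dp}

A \emph{branch decomposition} is a rooted binary tree whose leaves are the edges of $G$. The set $C$ of edges below a node is a \emph{cluster}. Its vertex set is $V(C)$, and its \emph{boundary} $\partial C$ consists of the vertices incident to edges both in and outside $C$. The \emph{width} $b\ge1$ bounds the size of all boundaries, and $D\ge1$ bounds the depth. For a graph of treewidth $\tau$, a decomposition with $b=O(\tau)$ and $D=O(\log n)$ can be found in time $2^{O(\tau)}n^{O(1)}$ by~\cite{Korhonen} and the balancing lemma of~\cite{EKM}.

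Fix for each vertex an incident \emph{home} edge. A vertex \emph{belongs} to $C$ if its home edge is in $C$. A demand is \emph{active} at $C$ if exactly one of its ends, the \emph{inner end}, belongs to $C$. Any path from the inner end to the other end meets $\partial C$, and uses only edges of $C$ until it does. The \emph{length} of a demand is the distance between its ends.

\subsection{Bounded requirements}

For vertex requirements, dynamic programs of this kind appear in~\cite{BZ,CDELV}.

\begin{lemma}\label{lem:dp}
Suppose that all requirements are at most $k$ and at most $\alpha$ demands are active at each cluster. Then an optimal solution can be found in time $(k+1)^{O(2^b(\alpha+k))}$ times the number of edges and demands.
\end{lemma}

\begin{proof}
Let $x\in\{0,\dots,k\}^C$ and $B\subseteq\partial C$. Consider the least value of $x(\delta(U)\cap C)$ over sets $U\subseteq V(C)$ with $U\cap\partial C=B$. We record this value
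\begin{itemize}
\item with no further condition, as $\sigma(B)$;
\item subject to $v\in U$, as $\sigma_v(B)$, for each inner end $v$ of an active demand;
\item subject to $U$ splitting some demand of requirement $\rho$ whose ends both belong to $C$, as $\tau_\rho(B)$, for $1\le\rho\le k$.
\end{itemize}
Values above $k$, and empty minima, are recorded as $k$. The list of these values is the \emph{signature} of $x$. There are at most $(k+1)^{2^b(1+\alpha+k)}$ signatures. At the root, $x$ is feasible exactly when $\tau_\rho(\emptyset)\ge\rho$ for all $\rho$.

Let $C$ have children $C_1,C_2$, whose signatures we mark by superscripts. The minima below range over $B'\subseteq\partial C_1\cup\partial C_2$ with $B'\cap\partial C=B$, and $B_j=B'\cap\partial C_j$. Given $B'$, the parts of $U$ in the two children can be chosen independently. Hence, up to the cap $k$,
\[
\sigma(B)=\min\bigl(\sigma^1(B_1)+\sigma^2(B_2)\bigr),\qquad
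\sigma_v(B)=\min\bigl(\sigma^1_v(B_1)+\sigma^2(B_2)\bigr)
\]
for $v$ belonging to $C_1$, and symmetrically for $C_2$. Likewise $\tau_\rho(B)$ is the least of $\tau^1_\rho(B_1)+\sigma^2(B_2)$, $\sigma^1(B_1)+\tau^2_\rho(B_2)$, and the values
\[
\sigma^1_u(B_1)+\sigma^2_v(\partial C_2\setminus B_2),\qquad
\sigma^1_u(\partial C_1\setminus B_1)+\sigma^2_v(B_2)
\]
for demands $(u,v,\rho)$ with $u$ belonging to $C_1$ and $v$ to $C_2$. So the signatures of the children determine that of $C$. We compute a lightest vector for each signature, from the leaves up.
\end{proof}

\subsection{Reducing the number of active demands}

Merging nearby active terminals is the idea behind the Steiner forest schemes of~\cite{BHM,EKM}. We do it before the dynamic program starts, by strengthening the demands.

We keep the demands of each requirement $\rho$ partitioned into \emph{groups}, and ask that all ends in a group lie in one $\rho$-class. At first the groups are the connected components of the graph formed by these demands, which asks nothing new. A \emph{merge at $C$} takes demands of equal requirement that are active at $C$ and unites their groups. Its \emph{spread} is the greatest distance between their inner ends.

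\begin{lemma}\label{lem:merge}
\begin{itemize}
\item[(i)] Let $H$ be a solution. Any family of merges at one cluster $C$, for one requirement $\rho$ and with spread at most $\mu$, can be satisfied by adding weight at most $2b\rho\mu$ to $H$.
\item[(ii)] Suppose that after some merges, for each cluster $C$, at most $\alpha$ groups contain a demand active at $C$. Then the groups are equivalent to a set of demands of which at most $2\alpha$ are active at each cluster.
\end{itemize}
\end{lemma}

\begin{proof}
(i) In the class tree of $H$ for $\rho$, mark the at most $b$ classes that meet $\partial C$. Let $K$ be an unmarked class that contains the ends of an active demand. They are joined by $\rho$ edge-disjoint paths, each of which meets $\partial C$. So each path enters and leaves a branch at $K$ that contains a marked class. A branch admits fewer than $\rho/2$ such paths, so at least three branches at $K$ contain marked classes. A tree with at most $b$ marked nodes has at most $b$ nodes of this kind. Hence the active demands lie in at most $2b$ classes. We make all required identifications among these classes with fewer than $2b$ paths of length at most $\mu$, each bought $\rho$ times.

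(ii) List the ends of each group in the left-to-right order of their home edges, and replace the group by demands between consecutive ends. At most two of these are active at $C$, and none is unless some but not all of the ends belong to $C$.

It remains to show that such a group contains a demand active at $C$. If not, each of its demands has both ends or neither end belonging to $C$, and both kinds occur. Demands of different kinds share no end, so some merge, at a cluster $C'$, involved both kinds. The first kind is active at $C'$, which forces $C'\subsetneq C$. Then the second kind cannot be active at $C'$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:few}
Fix $k$, $b$ and $\gamma\in(0,1)$, and let $D=O(\log n)$. In polynomial time we can strengthen an instance with requirements at most $k$ so that its optimum grows by at most $\gamma w(G)$ and $O(\log\log n)$ demands are active at each cluster. The new requirements are at most $k$.
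\end{lemma}

\begin{proof}
We apply three rules for each requirement $\rho$. Each rule costs at most $\gamma w(G)/3$ over all $\rho$.

\medskip\noindent\textbf{Rule 1.}
Put $\eta=\gamma/(3k^3)$. For each end $u$ of a demand of requirement $\rho$, let $\ell(u)$ be the greatest length of such a demand at $u$. Add the demand $(u,u',\rho)$ whenever $d(u,u')\le\eta\min\{\ell(u),\ell(u')\}$. This changes no value $\ell(u)$. Form the initial groups from the enlarged set of demands. Then:
\begin{itemize}
\item[$(*)$] Two demands of requirement $\rho$ and length at least $s$ are in the same group if they have ends within $\eta s$ of each other.
\end{itemize}
To bound the cost, let $H$ be an optimal solution and view the new demands as edges between its $\rho$-classes. Take a rooted spanning forest of this graph, and buy $\rho$ copies of a shortest path for each of its edges. The length of that path is at most $\eta$ times the diameter of the child class. By Lemma~\ref{lem:diam}, the cost over all $\rho$ is at most $\eta k^2w(H)\le\eta k^3w(G)$.

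The other two rules are merges. We pay for them by applying Lemma~\ref{lem:merge}(i) to one optimal solution of the enlarged instance.

\medskip\noindent\textbf{Rule 2.}
A demand has \emph{scale} $s$, a power of two, if its length is in $[s,2s)$. Let $\nu>1+20/\eta$ be a constant chosen below. Suppose that $\nu$ demands of requirement $\rho$ and scale $s$, from distinct groups, are active at a cluster $C$, and that their inner ends are within $2s$ of one vertex of $\partial C$. Then merge them. Repeat for as long as possible. Each such merge costs at most $8b\rho s$.

To count the merges, fix a maximal set $N_s$ of terminals at pairwise distance more than $\eta s/2$. By $(*)$, the demands of requirement $\rho$ and scale $s$ with an end within $\eta s/2$ of a given point of $N_s$ lie in one group, if there are any. Call it the group of that point.

A merge unites the groups of $\nu$ distinct points of $N_s$, at pairwise distance at most $5s$. None of these points is $(8s,\eta/32)$-flat. Otherwise their distances from the witness would be more than $\eta s/4$ apart and lie in an interval of length $5s$, contrary to the choice of $\nu$. Let $A$ be the set of points of $N_s$ that are not $(8s,\eta/32)$-flat. Each merge lowers the number of distinct groups of points of $A$ by $\nu-1$, and that number never rises. So there are at most $|A|/(\nu-1)$ merges for this $s$ and $\rho$. By Lemma~\ref{lem:flat}, the total cost is at most $bk^2c(\eta/32)w(G)/(\nu-1)$. We choose $\nu$ to make this at most $\gamma w(G)/3$.

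\medskip\noindent\textbf{Rule 3.}
Put $\theta=\gamma/(12bk^2(D+1))$. For each $C$ and $z\in\partial C$, merge the active demands of requirement $\rho$ whose inner ends are within $\theta w(C)$ of $z$. Clusters of equal depth are disjoint, so the total cost is at most $4bk^2\theta(D+1)w(G)=\gamma w(G)/3$.

\medskip
Now fix $C$ and $\rho$. For each active demand follow a shortest path from its inner end to its other end, and let $z$ be the first vertex of $\partial C$ on it. The distance from the inner end to $z$ is at most the length of the demand and at most $w(C)$. Consider the demands with a given $z$. Those of length at most $\theta w(C)$ lie in one group by Rule~3. Those of length at least $2w(C)/\eta$ lie in one group by $(*)$. The others have $O(\log(1/(\theta\eta)))=O(\log\log n)$ scales, and by Rule~2 each scale meets fewer than $\nu$ groups. Lemma~\ref{lem:merge}(ii) finishes the proof.
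\end{proof}

When the requirements are large we use a simpler rule, whose cost does not depend on their size.

\begin{lemma}\label{lem:few2}
Suppose the requirements take $\Lambda$ distinct values. In polynomial time we can strengthen the instance, using the same values, so that its optimum grows by a factor of at most $1+\epsilon$ and $O(\Lambda^2bD/\epsilon)$ demands are active at each cluster.
\end{lemma}

\begin{proof}
Put $p=\lceil8b(D+1)\Lambda/\epsilon\rceil$. Fix $C$ and $\rho$, and let $A$ be the set of inner ends of active demands of requirement $\rho$. Start with the vertices of $\partial C$ as centers, and $p$ times add a vertex of $A$ farthest from the current centers. Let $\mu$ be the greatest distance from a vertex of $A$ to the final centers. Assign each inner end to a nearest center, and merge the demands assigned to the same center. These merges have spread at most $2\mu$ and leave at most $p+b$ groups.

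The added centers are at distance at least $\mu$ from each other and from $\partial C$. An optimal solution $H$ has $\rho$ edge-disjoint paths in $C$ from each of them to $\partial C$. The first $\mu/2$ units of all these paths do not overlap, so $p\rho\mu/2\le w(H\cap C)$. By Lemma~\ref{lem:merge}(i), the merges cost at most $8b\,w(H\cap C)/p$. The sum over all $C$ and $\rho$ is at most $\epsilon\,\OPT$. Apply Lemma~\ref{lem:merge}(ii).
\end{proof}

\subsection{Unbounded requirements}

A signature has $2^b$ entries, which is too many when $b$ is logarithmic. Instead we summarize the outside of a cluster by a multigraph on its boundary. Summaries by small graphs are used for bounded requirements in~\cite{CDKLLPSV}.

\begin{lemma}\label{lem:dp2}
Suppose that $G$ has $m$ edges, the largest requirement is $k$, and at most $\alpha$ demands are active at each cluster. Then an optimal solution can be found in time $(2km)^{O(D^2(\alpha+1)b^4)}$.
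\end{lemma}

\begin{proof}
An \emph{obligation} $\beta$ is a list of integer vectors indexed by vertices. A multigraph \emph{routes} $\beta$ if it carries integer flows, one for each vector and with that vector as its net outflow, that together use each edge at most once. A sum of multigraphs routes $\beta$ exactly when $\beta$ is a sum of lists routed by the summands. For a multigraph $M$, let $\beta(M)$ contain, for each pair $p,q$ of its vertices, the vector $\mathbf 1_p-\mathbf 1_q$ times the number of $pq$ edges. If $Y$ routes $\beta(M)$, then every cut is at least as large in $Y$ as in $M$.

A \emph{context} for $C$ is a multigraph on $\partial C$ with even degrees and at most $2k(m-|C|)$ edges. A subproblem consists of a cluster $C$, a context $M$ and a set $\mathcal O$ of obligations. It asks for a lightest $x\in\{0,\dots,k\}^C$ such that
\begin{enumerate}
\item $2x$ routes each obligation in $\mathcal O$, separately; and
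\item $\lambda_{2x+M}(u,v)\ge2\rho$ for each demand $(u,v,\rho)$ whose ends both belong to $C$.
\end{enumerate}
The root, with empty $M$ and $\mathcal O$, is the original problem. A leaf is solved by enumeration. For a cluster with children $C_1,C_2$ we try all ways of making the following choices.
\begin{itemize}
\item Write each $\beta\in\mathcal O$ as $\beta^1+\beta^2$.
\item For each demand $(u,v,\rho)$ with $u$ belonging to $C_1$ and $v$ to $C_2$, write $2\rho(\mathbf 1_u-\mathbf 1_v)$ as $\beta^0+\beta^1+\beta^2$.
\item For $j=1,2$, choose a context $M_j$ for $C_j$ and write $\beta(M_j)$ as $\beta^0+\beta^{3-j}$.
\end{itemize}
Each $\beta^0$ must be routed by $M$, which we check by enumeration. For $j=1,2$, each $\beta^j$ must be supported on $V(C_j)$ and becomes an obligation of $C_j$. We solve the two subproblems recursively and keep the lightest union.

Such a union $x=x_1+x_2$ is feasible. Condition~1 holds by construction, and so does condition~2 for demands with one end belonging to each child. Since $2x_2+M$ routes $\beta(M_1)$, every cut is at least as large in $2x+M$ as in $2x_1+M_1$. So condition~2 also holds for demands inside $C_1$, and likewise for $C_2$.

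Conversely, let $x=x_1+x_2$ be feasible. Its flows give the first two kinds of choice. All degrees of $2x+M$ are even, so by Theorem~\ref{thm:mader} we can split off every vertex outside $V(C_1)$. The result is $2x_1+M_1$ for some context $M_1$, and it satisfies condition~2 for $C_1$. The edges of $M_1$ correspond to edge-disjoint trails in $2x_2+M$, which therefore routes $\beta(M_1)$. We obtain $M_2$ in the same way. So some choice makes both $x_1$ and $x_2$ feasible.

Each level adds at most $\alpha+1$ obligations, each with at most $b^2$ vectors. Every decomposition above is determined by its entries on $\partial C_1\cup\partial C_2$, and we need only try entries of absolute value at most $2km$. Thus a call takes $(2km)^{O(D(\alpha+1)b^4)}$ steps and recursive calls, and the recursion has depth $D$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

It suffices to obtain the factor $1+O(\epsilon)$, with an absolute hidden constant, for $\epsilon\le1/2$.

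\subsection{Proof of Theorem~\ref{thm:main}}

\begin{theorem}[Prize-collecting clustering~\cite{BHM}; see also~\cite{EKM}]\label{thm:pc}
Given a graph with vertex potentials $\phi\ge0$, one can find in polynomial time a forest $J$ with $w(J)\le2\sum_v\phi(v)$ and the following property. For every subgraph $Y$ there is a vertex set $U$ with $\sum_{v\in U}\phi(v)\le w(Y)$, such that any two vertices outside $U$ that are connected in $Y$ are connected in $J$.
\end{theorem}

\begin{theorem}[Contraction decomposition~\cite{DHK,Klein}]\label{thm:contraction}
For any $p$, the edges of a $K_h$-minor-free graph can be partitioned in polynomial time into $p$ sets such that contracting any one set leaves treewidth $O_h(p)$. For planar graphs and fixed $p$, the partition and the corresponding branch decompositions of width $O(p)$ can be found in linear time.
\end{theorem}

\paragraph{Step 1.}
Find a $2$-approximate Steiner forest $F$ for the pairs that have demands, so that $w(F)\le2\,\OPT$. Contract each tree $K$ of $F$ to a vertex of potential $k\,w(K)/\epsilon$, give other vertices potential zero, and apply Theorem~\ref{thm:pc}. The components of $F\cup J$ partition the demands into subinstances. If these have terminal sets $Q_j$ and optima $\OPT_j$, then
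\[
\sum_j\St(Q_j)\le(2+4k/\epsilon)\OPT\qquad\text{and}\qquad\sum_j\OPT_j\le(1+\epsilon)\OPT .
\]
The first bound is immediate. For the second, let $Y$ be the image of an optimal solution $H$ in the contracted graph, and take $U$ from Theorem~\ref{thm:pc}. Serve the demands in each tree of $U$ by $k$ copies of that tree, at total cost at most $\epsilon\,\OPT$. Every other demand is served by a single component of $H$. Two such demands served by the same component lie in the same subinstance. This proves the bound.

It is therefore enough to solve an instance at cost $(1+\epsilon)\OPT+\gamma\,\St(Q)$ with $\gamma=\epsilon^2/k$, and to add up the solutions of the subinstances.

\paragraph{Steps 2--5.}
Construct $G^*$ by Theorem~\ref{thm:spanner}, keeping only the component that contains $Q$. By Theorem~\ref{thm:structure} it contains a solution of weight at most $(1+\epsilon)\OPT$. Put $f=f(h,\epsilon)$. Apply Theorem~\ref{thm:contraction} with $p=\lceil2kf/\gamma\rceil$ and contract the lightest set. This does not increase the optimum, and the contracted graph has a branch decomposition of constant width and logarithmic depth.

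Apply Lemma~\ref{lem:few} so that the optimum grows by at most $\gamma\,\St(Q)/2$; this is possible since $w(G^*)\le f\,\St(Q)$. Solve the new instance by Lemma~\ref{lem:dp}. As $\alpha=O(\log\log n)$, the factor $(k+1)^{O(2^b(\alpha+k))}$ is a constant power of $\log n$, and so is $O(n)$.

Finally add $k$ copies of each contracted edge, at cost at most $\gamma\,\St(Q)/2$. The result is feasible, because every cut either contains a contracted edge or is a cut of the contracted graph.

\paragraph{Planar instances of $k$-ECP.}
Here $\St(Q)\le\OPT$, so Step 1 is unnecessary. Use Lemma~\ref{lem:planar} with $\gamma=\epsilon/k$. Take the trees $T_i$ of Theorem~\ref{thm:separation} for an optimal solution, and the subgraphs $Y_i$ that Lemma~\ref{lem:planar} gives for the sets $V(T_i)\cap Q$. The sum of the $Y_i\setminus Z$ and $k$ copies of $Z$ weighs at most $(1+2\epsilon)\OPT$. It is feasible: a cut that avoids $Z$ and separates terminals $u,v$ is crossed by at least $\min\{r(u),r(v)\}$ of the $Y_i\setminus Z$.

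Contract as above, giving each new vertex the greatest requirement among the vertices merged into it. The instance asks that, for each $\rho\le k$, the set $\{v:r(v)\ge\rho\}$ lie in one $\rho$-class. Replace each of these sets by demands between vertices that are consecutive in the order of the home edges. Then at most $2k$ demands are active at any cluster, and Lemma~\ref{lem:dp} takes linear time. The total time is $O(n\log n)$. \qed

\subsection{Proof of Theorem~\ref{thm:unbounded}}

\begin{theorem}[Le~\cite{Le26}, Theorem 2]\label{thm:le}
Given a $K_h$-minor-free graph $G$, one can sample in polynomial time a weighted graph $G'$ with $V(G')=V(G)$ and treewidth $O_h(\log n/\epsilon)$ such that, for all $u,v$, we have $d_{G'}(u,v)\ge d(u,v)$ and $\mathbb E[d_{G'}(u,v)]\le(1+\epsilon)d(u,v)$.
\end{theorem}

\paragraph{Part (a).}
We first reduce to polynomially bounded requirements. Let $\Omega$ be the value of the cut LP, so that $\Omega\le\OPT\le2\Omega$. Let $m$ be the number of edges, $B=\lceil2m/\epsilon^2\rceil$ and $\theta_i=\epsilon\Omega/(mB^i)$. Fix an optimal solution $x$. For some $0\le i<\lceil1/\epsilon\rceil$, the edges with weight in $(\theta_{i+1},\theta_i]$ contribute at most $\epsilon\,\OPT$ to $x$. The algorithm tries every $i$. Put $R=B^{i+1}$, and let $x'$ be the restriction of $x$ to the edges of weight at most $\theta_i$.

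The solution $x$ has at most $2\Omega/\theta_i\le\epsilon R$ copies of edges heavier than $\theta_i$. So $x'/(1-\epsilon)$ fractionally satisfies all demands of requirement more than $R$. We solve the cut LP for these demands on the edges of weight at most $\theta_i$, and round up. This costs at most $w(x')/(1-\epsilon)+\epsilon\Omega$.

The other demands are satisfied by the part of $x$ on edges heavier than $\theta_{i+1}$, together with $R$ copies of every other edge. So their optimum is at most $\OPT-w(x')+2\epsilon\,\OPT$. It therefore suffices to approximate instances with requirements at most $R=n^{O(1/\epsilon)}$.

Round each requirement up to the next number of the form $\lfloor(1+\epsilon)^j\rfloor$. This leaves $\Lambda=O(\log n)$ values. The increments, taken as demands of their own, are fractionally satisfied by $\epsilon$ times an optimal solution. By Jain's theorem, rounding raises the optimum by a factor of at most $1+2\epsilon$.

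Sample $G'$ by Theorem~\ref{thm:le}. Replacing each copy of an edge by a shortest path in the other graph turns solutions into solutions, in both directions. So the expected optimum in $G'$ is at most $1+\epsilon$ times that in $G$, and a solution in $G'$ gives one in $G$ that is no heavier. The graph $G'$ has a branch decomposition with $b,D=O(\log n)$. Lemmas~\ref{lem:few2} and~\ref{lem:dp2} solve the problem in $G'$ up to a factor $1+\epsilon$ within the stated time.

\paragraph{Part (b).}
Let $\rho_0$ be the least positive vertex requirement, and let $f=f(h,\epsilon)$ be as in Theorem~\ref{thm:spanner}. An optimal solution divided by $\rho_0$ is feasible for the cut LP of the Steiner tree problem on $Q$. Hence $\St(Q)\le2\,\OPT/\rho_0$.

If $\rho_0\ge f/\epsilon$, solve the cut LP on $G^*$ and round up. By Theorem~\ref{thm:structure} the LP value is at most $(1+\epsilon)\OPT$. Rounding adds at most $w(G^*)\le2f\,\OPT/\rho_0\le2\epsilon\,\OPT$. If $\rho_0<f/\epsilon$, then all requirements are bounded by a constant, and Theorem~\ref{thm:main} applies. \qed

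\begin{thebibliography}{99}\small

\bibitem{BHM} M.~Bateni, M.~Hajiaghayi and D.~Marx. Approximation schemes for Steiner forest on planar graphs and graphs of bounded treewidth. \emph{J. ACM} 58(5), 2011.

\bibitem{BCKK} K.~B\'erczi, K.~Chandrasekaran, T.~Kir\'aly and S.~Kulkarni. Splitting-off in hypergraphs. ICALP 2024. arXiv:2307.08555.

\bibitem{BD} A.~Borchers and D.-Z.~Du. The $k$-Steiner ratio in graphs. \emph{SIAM J. Comput.} 26(3), 1997.

\bibitem{BDT} G.~Borradaile, E.~Demaine and S.~Tazari. Polynomial-time approximation schemes for subset-connectivity problems in bounded-genus graphs. \emph{Algorithmica} 68(2), 2014.

\bibitem{BK} G.~Borradaile and P.~Klein. The two-edge connectivity survivable-network design problem in planar graphs. ICALP 2008. Full version arXiv:1302.2184.

\bibitem{BKM} G.~Borradaile, P.~Klein and C.~Mathieu. An $O(n\log n)$ approximation scheme for Steiner tree in planar graphs. \emph{ACM Trans. Algorithms} 5(3), 2009.

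\bibitem{BLW} G.~Borradaile, H.~Le and C.~Wulff-Nilsen. Minor-free graphs have light spanners. FOCS 2017.

\bibitem{BZ} G.~Borradaile and B.~Zheng. A PTAS for three-edge connectivity in planar graphs. arXiv:1611.03889, 2016. Conference version in APPROX 2017.

\bibitem{BP} R.~Bourneuf and M.~Pilipczuk. Bounding $\epsilon$-scatter dimension via metric sparsity. SODA 2025.

\bibitem{CDELV} P.~Chalermsook, S.~Das, G.~Even, B.~Laekhanukit and D.~Vaz. Survivable network design for group connectivity in low-treewidth graphs. APPROX 2018.

\bibitem{CDKLLPSV} P.~Chalermsook, S.~Das, Y.~Kook, B.~Laekhanukit, Y.~P.~Liu, R.~Peng, M.~Sellke and D.~Vaz. Vertex sparsification for edge connectivity. SODA 2021. arXiv:2007.07862.

\bibitem{CCK} K.~Chandrasekaran, C.~Chekuri and S.~Kulkarni. Hypergraph splitting-off via element-connectivity preserving reductions. arXiv:2508.18637, 2025.

\bibitem{CCLMST} H.-C.~Chang, J.~Conroy, H.~Le, L.~Milenkovi\'c, S.~Solomon and C.~Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. SODA 2024.

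\bibitem{CK} C.~Chekuri and N.~Korula. A graph reduction step preserving element-connectivity and applications. ICALP 2009. arXiv:0902.2795.

\bibitem{CA} V.~Cohen-Addad. Bypassing the surface embedding: approximation schemes for network design in minor-free metrics. STOC 2022.

\bibitem{CFKL} V.~Cohen-Addad, A.~Filtser, P.~Klein and H.~Le. On light spanners, low-treewidth embeddings and efficient traversing in minor-free graphs. FOCS 2020.

\bibitem{DHK} E.~Demaine, M.~Hajiaghayi and K.~Kawarabayashi. Contraction decomposition in $H$-minor-free graphs and algorithmic applications. STOC 2011.

\bibitem{DHM} E.~Demaine, M.~Hajiaghayi and B.~Mohar. Approximation algorithms via contraction decomposition. \emph{Combinatorica} 30(5), 2010.

\bibitem{Dvorak} Z.~Dvo\v{r}\'ak. Constant-factor approximation of the domination number in sparse graphs. \emph{European J. Combin.} 34(5), 2013.

\bibitem{EKMPS} E.~Eiben, M.~Kumar, A.~Mouawad, F.~Panolan and S.~Siebertz. Lossy kernels for connected dominating set on sparse graphs. \emph{SIAM J. Discrete Math.} 33(3), 2019.

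\bibitem{EKM} D.~Eisenstat, P.~Klein and C.~Mathieu. An efficient polynomial-time approximation scheme for Steiner forest in planar graphs. SODA 2012. arXiv:1110.1320.

\bibitem{EMV} R.~Erickson, C.~Monma and A.~Veinott. Send-and-split method for minimum-concave-cost network flows. \emph{Math. Oper. Res.} 12(4), 1987.

\bibitem{GH} R.~Gomory and T.~C.~Hu. Multi-terminal network flows. \emph{J. SIAM} 9(4), 1961.

\bibitem{HOQRS} J.~van den Heuvel, P.~Ossona de Mendez, D.~Quiroz, R.~Rabinovich and S.~Siebertz. On the generalised colouring numbers of graphs that exclude a fixed minor. \emph{European J. Combin.} 66, 2017.

\bibitem{Jain} K.~Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. \emph{Combinatorica} 21(1), 2001.

\bibitem{Jones} P.~Jones. Rectifiable sets and the traveling salesman problem. \emph{Invent. Math.} 102, 1990.

\bibitem{Klein} P.~Klein. A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights. \emph{SIAM J. Comput.} 37(6), 2008.

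\bibitem{Korhonen} T.~Korhonen. A single-exponential time 2-approximation algorithm for treewidth. FOCS 2021.

\bibitem{Le20} H.~Le. A PTAS for subset TSP in minor-free graphs. SODA 2020.

\bibitem{Le26} H.~Le. Planar graphs embed into graphs with treewidth $O(\log n/\epsilon)$. arXiv:2611.31072, 2026.

\bibitem{Mader} W.~Mader. A reduction method for edge-connectivity in graphs. \emph{Ann. Discrete Math.} 3, 1978.

\bibitem{NTZ} M.~Neuwohner, V.~Traub and R.~Zenklusen. Approximation schemes for planar graph connectivity problems. arXiv:2512.21128, 2025.

\end{thebibliography}

\end{document}
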